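\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\e}{{\rm e}}
\newcommand{\de}{{\rm d}}
\newcommand{\sing}{{\rm sing}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sT}{\mathsf{T}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Optimal regularity for $1/2$-harmonic maps]{Optimal regularity for minimizing $1/2$-harmonic maps into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

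\begin{abstract}
We determine, for every $m$, the largest possible dimension of the singular set of a minimizing $1/2$-harmonic map with values in $\Sp^{m-1}$. Such a map is smooth in dimension $n<\min\{m,6\}$, and its singular set has codimension at least $\min\{m,6\}$ in higher dimensions. We show that this bound is attained for all $m$ and $n$. It improves the codimension $3$ estimate of Millot and Pegon for every $m\geq 4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The study of $1/2$-harmonic maps began with the work of F.~Da Lio \& T.~Rivi\`ere \cite{DaRi1,DaRi2}, who proved that they are smooth on the real line. In higher dimensions even energy minimizers may be discontinuous, and one asks how large the set of discontinuities can be. We answer this question when the target is a round sphere. We first fix the setting, which is that of \cite{MS,MP}.

For a bounded open set $\Omega\subset\R^n$ and a measurable map $u:\R^n\to\R^m$, let
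$$\mathcal E(u,\Omega):=\frac{\gamma_n}{4}\iint_{(\R^n\times\R^n)\setminus(\Omega^c\times\Omega^c)}\frac{|u(x)-u(y)|^2}{|x-y|^{n+1}}\,\de x\de y\,,\qquad \gamma_n:=\pi^{-\frac{n+1}2}\Gamma\big(\tfrac{n+1}2\big)\,.$$
We write $\widehat H^{1/2}(\Omega;\Sp^{m-1})$ for the set of $\Sp^{m-1}$-valued maps with $\mathcal E(u,\Omega)<\infty$.

\begin{definition}
We call $u\in\widehat H^{1/2}(\Omega;\Sp^{m-1})$ a \emph{minimizing $1/2$-harmonic map} in $\Omega$ if $\mathcal E(u,\Omega)\leq\mathcal E(v,\Omega)$ whenever $v\in\widehat H^{1/2}(\Omega;\Sp^{m-1})$ and $v-u$ has compact support in $\Omega$. Its \emph{singular set} $\sing(u)$ consists of the points of $\Omega$ having no neighborhood in which $u$ is continuous. A map is minimizing in $\R^n$ if it is minimizing in every ball.
\end{definition}

By the results of R.~Moser \cite{Mos} and V.~Millot \& Y.~Sire \cite{MS}, a minimizer is smooth outside $\sing(u)$, and this set has codimension at least $2$. V.~Millot \& M.~Pegon \cite{MP} showed that this is optimal for $m=2$, and raised the codimension to $3$ for $m\geq3$. Later work has treated other fractional exponents and the fine structure of the singular set, see \cite{MPS,HXZ} and the references therein. To our knowledge, the codimension $3$ bound has not been improved for any $m$. Our first theorem gives the correct value, which is
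$$n_\star:=\min\{m,6\}\,.$$

\begin{theorem}\label{main1}
Let $m\geq2$, let $\Omega\subset\R^n$ be a smooth bounded open set, and let $u\in\widehat H^{1/2}(\Omega;\Sp^{m-1})$ be a minimizing $1/2$-harmonic map in $\Omega$. Then $u$ is smooth in $\Omega$ if $n<n_\star$, the set $\sing(u)$ is locally finite in $\Omega$ if $n=n_\star$, and
$$\dim_{\mathcal H}\sing(u)\leq n-n_\star\qquad\text{if } n>n_\star\,.$$
\end{theorem}

The statement is new for $m\geq4$. Our second theorem shows that it cannot be improved for any pair $(n,m)$.

\begin{theorem}\label{main2}
For all $m\geq2$ and $n\geq n_\star$, there is a minimizing $1/2$-harmonic map from $\R^n$ into $\Sp^{m-1}$ whose singular set is a linear subspace of dimension $n-n_\star$. For $m\geq6$ one can take $u(x',x'')=(x'/|x'|,0)$, where $(x',x'')\in\R^6\times\R^{n-6}$.
\end{theorem}

Theorem \ref{main1} follows by dimension reduction from a Liouville theorem, in which stability is enough. Let $u:\R^n\to\Sp^{m-1}$ be $0$-homogeneous and smooth in $\R^n\setminus\{0\}$. We say that $u$ is a \emph{stable $1/2$-harmonic map} if $(-\Delta)^{\frac12}u$ is parallel to $u$ in $\R^n\setminus\{0\}$, and
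\begin{equation}\label{stable}
\int_{\R^n}\big|(-\Delta)^{\frac14}\varphi\big|^2\,\de x\geq\int_{\R^n}\big(u\cdot(-\Delta)^{\frac12}u\big)|\varphi|^2\,\de x
\end{equation}
for every $\varphi\in C_c^\infty(\R^n\setminus\{0\};\R^m)$ with $\varphi\cdot u=0$.

\begin{theorem}\label{main3}
Assume that $3\leq n\leq\min\{m-1,5\}$. Every $0$-homogeneous stable $1/2$-harmonic map from $\R^n$ into $\Sp^{m-1}$ which is smooth away from the origin is constant.
\end{theorem}

These results have a classical counterpart. For harmonic maps into $\Sp^{m-1}$ with $m\geq4$, the optimal codimension is $\min\{m,7\}$. This was proved in most cases by R.~Schoen \& K.~Uhlenbeck \cite{SU} and F.H.~Lin \& C.Y.~Wang \cite{LW}, using the Bochner formula, and was completed recently by X.~Li \cite{Li}. The number $7$ comes from the equator map of W.~J\"ager \& H.~Kaul \cite{JK}, and the same map accounts for the number $6$ here.

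Our proof of Theorem \ref{main3} is closest to \cite{Li}, and its basic tools are found there. One expands the restriction $g$ of $u$ to the unit sphere in spherical harmonics. One tests stability with conformal fields of the target, corrected by rotations built from the mean of $g$. In the hardest case one also uses the singular values of the linear part of $g$, and the derivatives of $u$, which go back as test fields to Y.L.~Xin \cite{Xin} and A.~El Soufi \cite{ES}.

The nonlocal problem has two additional features. First, the equation for $g$, the equation for the derivatives of $u$, and the stability inequality involve three different operators on the sphere. In the local problem these operators differ by constants. Here their differences are nonlocal and produce cubic and quartic terms in $g$. Second, the second variation along a conformal field contains a quartic double integral that we cannot afford to discard. We bound it from below by comparison with the identity map (Lemma \ref{quartic}), which settles $n=3$ and $n=4$. For $n=5$ the equator map is only slightly unstable. We then give each direction of the target a weight depending on the corresponding singular value, and use a conservation law to control the mean of $g$. This leads to a single polynomial inequality which covers all $m\geq6$.

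For $m\in\{3,4,5\}$, the examples in Theorem \ref{main2} come from a degree argument. We do not determine whether they are given by $x/|x|$, as they are for $m=2$ by \cite{MP}.

\subsection*{Notation}
Points of $\R^{n+1}_+=\R^n\times(0,\infty)$ are written $\mathbf x=(x,x_{n+1})$. Balls of $\R^n$ are denoted by $D_r(x)$ and upper half balls by $B_r^+$.

\noindent$\bullet$ Integrals with no domain indicated are taken over $\Sp^{n-1}$ with its uniform \emph{probability} measure, and $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ refer to the corresponding $L^2$ space. For an operator $\sT\geq0$ we set $\|f\|_\sT^2:=\langle\sT f,f\rangle$.

\noindent$\bullet$ For a function $f$ on $\Sp^{n-1}$, $f_\ell$ is its projection on the spherical harmonics of degree $\ell$, and $f^\circ:=f-f_0$. In double integrals, $[f]:=f(x)-f(y)$. For $v\in\R^n$, $\partial_vf$ is the restriction to $\Sp^{n-1}$ of the derivative along $v$ of the $0$-homogeneous extension of $f$.

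\noindent$\bullet$ For $a,b\in\R^m$, $a\wedge b$ is the skew-symmetric matrix $\xi\mapsto(b\cdot \xi)a-(a\cdot \xi)b$. Its operator norm is $(|a|^2|b|^2-(a\cdot b)^2)^{1/2}$.

\section{Harmonic extension \& homogeneous functions}

\subsection{Harmonic extension and dimension reduction}
Let $u^\e$ be the Poisson extension to $\R^{n+1}_+$ of a bounded map $u$. Let $G\subset\R^{n+1}_+$ be a bounded open set which is admissible in the sense of \cite{MP}, for instance a half ball or a cylinder $D_r\times(0,1)$. We denote by $\partial^0G$ the relative interior of $\partial G\cap\{x_{n+1}=0\}$, and set $\mathbf E(v,G):=\frac12\int_G|\nabla v|^2\,\de\mathbf x$. A map $v\in H^1(G;\R^m)$ with $|v|=1$ on $\partial^0G$ is a \emph{free boundary minimizer} if it minimizes $\mathbf E(\cdot,G)$ under this constraint, among maps which agree with $v$ outside a compact subset of $G\cup\partial^0G$.

Let $\bar\ell(m)$ be the supremum of the integers $\ell$ such that, for $1\leq j\leq\ell$, all $0$-homogeneous minimizing $1/2$-harmonic maps from $\R^j$ into $\Sp^{m-1}$ are constant. We use the following known results.

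\begin{theorem}\label{known}
Let $m\geq2$ and let $\Omega$ be a smooth bounded open set.
\begin{enumerate}
\item[(i)] {\rm\cite[Theorem 3.6]{MP}} A map $u\in\widehat H^{1/2}(\Omega;\Sp^{m-1})$ is minimizing in $\Omega$ if and only if $u^\e$ is a free boundary minimizer in every admissible $G$ with $\overline{\partial^0G}\subset\Omega$.
\item[(ii)] {\rm\cite{HL}, \cite[Theorems 3.2, 3.3, Corollary 3.9]{MP}} A bounded free boundary minimizer is smooth up to $\partial^0G$ outside a relatively closed subset of $\partial^0G$. This set is empty if $n\leq\bar\ell(m)$, locally finite if $n=\bar\ell(m)+1$, and of dimension at most $n-\bar\ell(m)-1$ otherwise. The same holds for the singular set of a minimizing $1/2$-harmonic map.
\item[(iii)] {\rm\cite{DuS,HL}} There are $\varepsilon_0,r_0,\alpha,C>0$, depending only on $n$ and $m$, such that every free boundary minimizer in $B_1^+$ with $|v|\leq1$ and $\mathbf E(v,B_1^+)\leq\varepsilon_0$ satisfies $\|v\|_{C^{0,\alpha}(B^+_{r_0})}\leq C$.
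\item[(iv)] {\rm\cite[Theorem 1.4, Proposition 4.7]{MP}} $\bar\ell(2)=1$, and $\bar\ell(m)\geq2$ for $m\geq3$.
\end{enumerate}
\end{theorem}

\subsection{The $1/2$-Laplacian of homogeneous functions}
From now on $n\geq3$. Let $0\leq\alpha\leq\frac{n-1}2$ and $f\in C^\infty(\Sp^{n-1})$. Let $\Phi$ be the solution of
\begin{equation}\label{hemi}
-\Delta_{\Sp^n}\Phi+\alpha(n-1-\alpha)\Phi=0\ \text{ in }\Sp^n_+\,,\qquad\Phi=f\ \text{ on }\Sp^{n-1}\,,
\end{equation}
and let $\sT^\alpha f$ be its outer normal derivative. Since $|\mathbf x|^{-\alpha}\Phi(\mathbf x/|\mathbf x|)$ is the harmonic extension of $|x|^{-\alpha}f(x/|x|)$, we have
$$(-\Delta)^{\frac12}\big(|x|^{-\alpha}f(x/|x|)\big)=|x|^{-\alpha-1}(\sT^\alpha f)(x/|x|)\,.$$
The formula for the Fourier transform of homogeneous functions \cite[Chapter IV, \S4]{SW}, together with continuity at $\alpha=0$, shows that $\sT^\alpha$ acts on harmonics of degree $\ell$ as multiplication by
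\begin{equation}\label{eigen}
\sT^\alpha_\ell=\Lambda(\ell+\alpha)\Lambda(\ell+n-1-\alpha)\,,\qquad\Lambda(t):=\sqrt2\,\frac{\Gamma(\frac{t+1}2)}{\Gamma(\frac t2)}\,.
\end{equation}
Note that $\Lambda(0)=0$ and $\Lambda(t)\Lambda(t+1)=t$. Writing the singular integral for $(-\Delta)^{\frac12}$ in polar coordinates, we also get
\begin{equation}\label{kernel}
\sT^\alpha f(x)=\sT_0^\alpha f(x)+{\rm p.v.}\!\int\mathcal K^\alpha(x,y)\big(f(x)-f(y)\big)\,\de y\,,
\end{equation}
where $\mathcal K^\alpha(x,y):=\gamma_n|\Sp^{n-1}|\int_0^\infty t^{n-1-\alpha}|x-ty|^{-n-1}\,\de t$ is positive and symmetric.

We shall need three of these operators, and their differences:
$$\sA:=\sT^0\,,\quad\sB:=\sT^1\,,\quad\sP:=\sT^{\frac{n-1}2}\,,\qquad\sR:=\sP-\sA\,,\quad\sS:=\sP-\sB\,,\quad\sN:=\sB-\sA\,.$$
Their eigenvalues are denoted by $\sA_\ell$, $\sB_\ell$, and so on. In particular $\sA_0=0$ and $\sR_0=\sP_0$. The bounds in (ii) below are variants of those in \cite{Wat}.

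\begin{lemma}\label{mono}
{\rm(i)} The sequences $\sR_\ell$, $\sS_\ell$, $\sN_\ell$ are nonnegative and nonincreasing.

{\rm(ii)} With $t:=\ell+\frac{n-2}2$, we have $t<\sP_\ell<\sqrt{t^2+1/4}<t+\frac1{8t}$. In particular $\sP_\ell$, $\sA_\ell$ and $\sB_\ell$ are increasing.
\end{lemma}

\begin{proof}
(i) If $f$ has degree $\ell$, the solution of \eqref{hemi} is $\varphi_\ell^\alpha(\vartheta)f$, where $\vartheta$ is the distance to the pole. The equation for the profile $\varphi^\alpha_\ell$ has the potential $\alpha(n-1-\alpha)+\ell(\ell+n-2)\sin^{-2}\vartheta$. By the maximum principle, $\varphi_\ell^\alpha$ is nonnegative and nonincreasing in $\ell$. For $\alpha'\leq\alpha$, Green's formula gives
$$\sT_\ell^\alpha-\sT_\ell^{\alpha'}=(\alpha-\alpha')(n-1-\alpha-\alpha')\int_0^{\pi/2}\varphi_\ell^\alpha\varphi_\ell^{\alpha'}\sin^{n-1}\vartheta\,\de\vartheta\,,$$
and (i) follows.

(ii) We have $\sP_\ell\sP_{\ell+1}=(t+\frac12)^2$, and $\sP_\ell/t\to1$ by Stirling's formula. Put $y_\ell:=\sP_\ell^2/(t^2+\frac14)$. Then $y_\ell y_{\ell+1}=(t+\frac12)^4/\big((t+\frac12)^4+\frac14\big)$ is increasing, so $y_\ell<y_{\ell+2}<\dots<1$. For $y_\ell:=\sP_\ell/t$ the product $y_\ell y_{\ell+1}=1+\frac1{4t(t+1)}$ is decreasing, so $y_\ell>1$.
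\end{proof}

We next recall how linear functions act on spherical harmonics. Let $f$ have degree $\ell$, and let $\hat f$ be the homogeneous harmonic polynomial equal to $f$ on $\Sp^{n-1}$. Then $(v\cdot x)f=f^++f^-$, where $f^\pm$ has degree $\ell\pm1$ and $f^-=v\cdot\nabla\hat f/(2\ell+n-2)$. Hence
\begin{equation}\label{updown}
\partial_vf=(\ell+n-2)f^--\ell f^+\,.
\end{equation}
Now let $v$ run through an orthonormal basis of $\R^n$. The sums of $\|f^-\|^2$ and of $\|f^+\|^2$ are $\frac{\ell}{2\ell+n-2}\|f\|^2$ and $\frac{\ell+n-2}{2\ell+n-2}\|f\|^2$. If $h$ has degree $\ell+2$, the sum of $\langle f^+,h^-\rangle$ is $\langle f,h\rangle=0$. Thus, for a smooth $f$, an operator $\sT$ as above, and coefficients $c_\ell^\pm$ of polynomial growth,
\begin{multline}\label{sumv}
\sum_v\Big\|\sum_\ell\big(c^+_\ell f_\ell^++c_\ell^-f_\ell^-\big)\Big\|_\sT^2\\=\sum_\ell\frac{(\ell+n-2)(c_\ell^+)^2\,\sT_{\ell+1}+\ell(c_\ell^-)^2\,\sT_{\ell-1}}{2\ell+n-2}\,\|f_\ell\|^2\,.
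\end{multline}
We write $\widetilde\sT_\ell$ for the coefficient of $\|f_\ell\|^2$ when $c_\ell^\pm=1$, and we set
$$I_\ell(\sT):=\sT_1-\sT_0+\sT_\ell-\widetilde\sT_\ell\,,\qquad\text{so that } I_0(\sT)=0\,.$$

\begin{lemma}\label{quartic}
Let $\sT=\sT^\alpha$, let $g:\Sp^{n-1}\to\Sp^{m-1}$ be smooth, and for a smooth scalar function $f$ set $q_\sT(f):=\frac14\iint\mathcal K^\alpha[f]^2\,|[g]|^2$. Then
\begin{equation}\label{product}
\|fg\|_\sT^2=\langle(\sT-\sT_0)f,f\rangle+\int f^2\,g\cdot\sT g-q_\sT(f)\,.
\end{equation}
If $g^1,\dots,g^m$ are the components of $g$ in an orthonormal basis, $W_i\geq0$ and $\kappa\geq0$, then
\begin{equation}\label{qlow}
\sum_iW_i\,q_\sT(g^i)\geq2\kappa\sum_{i,\ell}\sqrt{W_i}\,I_\ell(\sT)\|g^i_\ell\|^2-\kappa^2I_1(\sT)\,.
\end{equation}
\end{lemma}

\begin{proof}
Since $|g|=1$, we have
$$|[fg]|^2=[f]^2+\tfrac12\big(f(x)^2+f(y)^2-[f]^2\big)|[g]|^2\,,$$
and \eqref{kernel} gives $g\cdot(\sT-\sT_0)g=\frac12\int\mathcal K^\alpha|[g]|^2\,\de y$. This proves \eqref{product}. We apply \eqref{product} to the identity map of $\Sp^{n-1}$ and use \eqref{sumv} to get
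$$\frac14\iint\mathcal K^\alpha[f]^2|x-y|^2=\sum_\ell I_\ell(\sT)\|f_\ell\|^2\,,\qquad\frac14\iint\mathcal K^\alpha|x-y|^4=I_1(\sT)\,.$$
It remains to integrate the pointwise inequalities
$$|[g]|^2\sum_iW_i[g^i]^2\geq\Big(\sum_i\sqrt{W_i}\,[g^i]^2\Big)^2\geq2\kappa|x-y|^2\sum_i\sqrt{W_i}\,[g^i]^2-\kappa^2|x-y|^4$$
against $\frac14\mathcal K^\alpha$.
\end{proof}

\section{Stable homogeneous $1/2$-harmonic maps}\label{secstable}

In this section $u(x)=g(x/|x|)$ is a stable $1/2$-harmonic map with $g\in C^\infty(\Sp^{n-1};\Sp^{m-1})$. The equation for $u$ reads
\begin{equation}\label{EL}
\sA g=\lambda g\,,\qquad\lambda:=g\cdot\sA g\,.
\end{equation}
We set $b:=g_0$ and
$$\mu_\ell:=\|g_\ell\|^2\,,\quad\beta:=\mu_0=|b|^2\,,\quad\rho:=\sum_{\ell\geq2}\mu_\ell\,,\quad\delta:=\sum_{\ell\geq2}(\sA_\ell-\sA_1)\mu_\ell\,.$$
Then $\beta+\mu_1+\rho=1$, and
\begin{equation}\label{energy}
E:=\int\lambda=\sA_1(1-\beta)+\delta\,.
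\end{equation}

\subsection{The stability inequality}
A \emph{tangent field} is a smooth map $\phi:\Sp^{n-1}\to\R^m$ with $\phi\cdot g=0$. We consider the symmetric bilinear forms
$$Q_\sT(\phi,\psi):=\langle\sT\phi,\psi\rangle-\int\lambda\,\phi\cdot\psi\,,\qquad Q:=Q_\sP\,,$$
and write $Q_\sT(\phi):=Q_\sT(\phi,\phi)$.

\begin{lemma}\label{jacobi}
Let $\phi$ be a tangent field, $M$ a skew-symmetric matrix, and $v\in\R^n$. Then $Q(\phi)\geq0$, and
$$Q(Mg,\phi)=\langle\sR Mg,\phi\rangle\,,\qquad Q_\sB(\partial_vg,\phi)=0\,,\qquad Q(\partial_vg,\phi)=\langle\sS\,\partial_vg,\phi\rangle\,.$$
\end{lemma}

\begin{proof}
Let $\Phi$ solve \eqref{hemi} with $\alpha=\frac{n-1}2$ and $f=\phi$. For $\chi\in C_c^\infty(\R)$, we use \eqref{stable} with the trace $\varphi$ of $\chi(\log|\mathbf x|)|\mathbf x|^{-\alpha}\Phi(\mathbf x/|\mathbf x|)$. The left hand side of \eqref{stable} is at most the Dirichlet integral of this extension. In polar coordinates this gives
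$$|\Sp^{n-1}|\,Q(\phi)\int_\R\chi^2+\int_{\Sp^n_+}|\Phi|^2\int_\R(\chi')^2\geq0\,.$$
Dilating $\chi$, we obtain $Q(\phi)\geq0$.

The first identity follows from $\sA Mg=\lambda Mg$. Next, $\partial_vu^\e$ is harmonic and homogeneous of degree $-1$, so its outer normal derivative on $\Sp^{n-1}$ is $\sB\,\partial_vg$. Differentiating the boundary condition $\partial_\nu u^\e=|x|^{-1}\lambda u$ along $v$, we see that $\sB\,\partial_vg-\lambda\,\partial_vg$ is parallel to $g$. This gives the other two identities.
\end{proof}

\subsection{Conformal fields and rotations}
For a unit vector $a\in\R^m$ we set $g^a:=a\cdot g$ and $\beta_a:=\beta-(a\cdot b)^2$, and we consider the tangent fields
$$\Pi a:=a-g^ag\,,\qquad Z_a:=(a\wedge b)g\,.$$
We also introduce
$$r:=\sR_0-\sR_1\,,\qquad z:=\sum_{\ell\geq2}(\sR_1-\sR_\ell)g_\ell\,,\qquad\text{so that }(\sR-\sR_1)g=rb-z\,.$$

\begin{lemma}\label{conf}
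For $\sT=\sT^\alpha$ and $|a|=1$, we have
\begin{align}
Q_\sT(\Pi a)&=\sT_0-E+\big\langle(2\sA+\sT-3\sT_0)g^a,g^a\big\rangle\notag\\
&\qquad+\int(g^a)^2\,g\cdot(\sT-\sA)g-q_\sT(g^a)\,,\label{QPi}\\
Q(Z_a,\Pi a)&=\sR_0\beta_a-\int g^a\,g\cdot(a\wedge b)(rb-z)\,,\label{QZPi}\\
Q(Z_a)&\leq\sR_0\beta\beta_a+\sR_1\|(a\wedge b)g^\circ\|^2\leq(\sR_1+r\beta)\beta_a\,.\label{QZ}
\end{align}
\end{lemma}

\begin{proof}
We have $\|\Pi a\|_\sT^2=\sT_0-2\sT_0\|g^a\|^2+\|g^ag\|^2_\sT$ and $|\Pi a|^2=1-(g^a)^2$. By \eqref{EL}, $\int\lambda(g^a)^2=\langle\sA g^a,g^a\rangle$. Hence \eqref{QPi} follows from \eqref{product}. By Lemma \ref{jacobi}, $Q(Z_a,\Pi a)=\langle(a\wedge b)\sR g,a-g^ag\rangle$. This is \eqref{QZPi}, because $a\cdot(a\wedge b)b=\beta_a$ and $g\cdot(a\wedge b)g=0$. Finally $Q(Z_a)=\|Z_a\|_\sR^2$, and \eqref{QZ} follows from Lemma \ref{mono}(i).
\end{proof}

\section{Minimizing $1/2$-harmonic maps into a sphere}

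We keep the notation of Section \ref{secstable}. Until Subsection \ref{secproofs} we assume that $3\leq n\leq5$, that $k:=m-1\geq n$, and that $g$ is not constant. The numerical facts used below are checked in the Appendix.

\subsection{Dimensions three and four}

\begin{proposition}\label{trace}
Under these assumptions, $n=5$ and $\beta\leq0.32$.
\end{proposition}

\begin{proof}
Let $\mu:=1-\beta>0$ and $\chi:=\|b\cdot g^\circ\|^2\leq\beta\mu$. We sum the inequalities $Q(\Pi a-Z_a)\geq0$ as $a$ runs through an orthonormal basis of $\R^m$.

By Lemma \ref{app1}, $I_\ell(\sP)\geq I_1(\sP)$ for $\ell\geq1$. Hence \eqref{qlow}, with $W_i=1$ and $\kappa=\mu$, gives $\sum_aq_\sP(g^a)\geq I_1(\sP)\mu^2$. From \eqref{QPi} we deduce
\begin{align*}
\sum_aQ(\Pi a)&\leq(k-2)(\sR_0-E)+2\langle\sR g,g\rangle-I_1(\sP)\mu^2\\
&=k\sR_0-(k-2)(\sA_1\mu+\delta)-2r\mu-2\langle g,z\rangle-I_1(\sP)\mu^2\,.
\end{align*}
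Since $\sum_a\beta_a=k\beta$ and $\|b\cdot g\|^2=\beta^2+\chi$, identity \eqref{QZPi} yields
\begin{align*}
-\sum_aQ(Z_a,\Pi a)&=-k\sR_0\beta+r(\beta\mu-\chi)+\int(b\cdot g)(g\cdot z)\\
&\leq-k\sR_0\beta+r(\beta\mu-\chi)+\beta\langle g,z\rangle+\sqrt\chi\,\|z\|\,.
\end{align*}
Since $\sum_a|(a\wedge b)\xi|^2=(k-1)(b\cdot\xi)^2+\beta|\xi|^2$, inequality \eqref{QZ} yields
$$\sum_aQ(Z_a)\leq k\sR_0\beta^2+\sR_1\big((k-1)\chi+\beta\mu\big)\,.$$
By Lemma \ref{mono}, $0\leq\sR_1-\sR_\ell\leq\min\{\sR_1,\sA_\ell-\sA_1\}$ for $\ell\geq2$. Thus $\langle g,z\rangle\geq0$ and $\|z\|^2\leq\sR_1\delta$, so that $2\sqrt\chi\,\|z\|\leq\frac{\sR_1}{k-2}\chi+(k-2)\delta$. Adding up, we find
$$0\leq\big(k\sR_0-2r-I_1(\sP)\big)\mu^2-(k-2)\sA_1\mu+\sR_1\beta\mu+\Big(\big(k-1+\tfrac1{k-2}\big)\sR_1-2r\Big)\chi\,.$$
The coefficient of $\chi$ is at least $3\sR_1-2r$, which is positive by Lemma \ref{app1}. We replace $\chi$ by $\beta\mu$, write $\mu=\mu^2+\beta\mu$, and divide by $\mu$. This gives $0\leq U_k\,\mu+V_k\,\beta$, where
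\begin{equation}\label{UV}
\begin{aligned}
U_k&:=k\sR_0-(k-2)\sA_1-2r-I_1(\sP)\,,\\
V_k&:=\big(k+\tfrac1{k-2}\big)\sR_1-(k-2)\sA_1-2r\,.
\end{aligned}
\end{equation}
Both decrease with $k$, because $\sR_1<\sR_0<\sA_1$. Hence $0\leq U_n\,\mu+V_n\,\beta$. By Lemma \ref{app1}, $U_n$ and $V_n$ are negative for $n=3,4$, which is impossible. For $n=5$ we get $2.009\,\beta\leq0.937(1-\beta)$, so $\beta\leq0.32$.
\end{proof}

\subsection{Dimension five}
We now assume that $n=5$, so that $m\geq6$. Write $g_1(x)=Lx$, where $L$ is an $m\times5$ matrix. Let $a_1,\dots,a_m$ be an orthonormal basis of eigenvectors of $LL^{\rm T}$, with eigenvalues $p_i\geq0$, and set
$$v_i:=L^{\rm T}a_i\,,\quad g^i:=a_i\cdot g\,,\quad b_i:=a_i\cdot b\,,\quad\beta_i:=\beta-b_i^2\,.$$
The vectors $v_i$ are orthogonal, $|v_i|^2=p_i$, $Lv_i=p_ia_i$, and $g^i_1=v_i\cdot x$. Hence $\|g^i_1\|^2=p_i/5$ and $\sum_ip_i=5\mu_1$. At most five of the $p_i$ are nonzero.

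For the equator map, the only unstable conformal fields are those with $p_i=0$. We therefore favor small values of $p_i$, through the weights
$$W_i:=\max\{1-p_i/2,\,0\}\,,\qquad\omega:=\sum_iW_i\,.$$
We denote by $W$ the matrix with $Wa_i=W_ia_i$. Since $m\geq6$, we have
\begin{equation}\label{weights}
\begin{gathered}
\omega\geq6-\tfrac52\mu_1=\tfrac72+\tfrac52(\beta+\rho)\,,\\
W_ip_i\leq\tfrac12\,,\qquad W_i^2p_i\leq\tfrac8{27}\,,\qquad W_i\big(p_i+\tfrac15\big)\leq0.605\,.
\end{gathered}
\end{equation}
Our test fields are $\phi_i-\frac32Z_{a_i}$, where $\phi_i:=\Pi a_i-\frac23\partial_{v_i}g$. By Lemma \ref{jacobi},
\begin{equation}\label{AB}
0\leq\sum_iW_i\,Q\big(\phi_i-\tfrac32Z_{a_i}\big)=\mathcal A+\mathcal B\,,
\end{equation}
where
$$\mathcal A:=\sum_iW_i\,Q(\phi_i)\,,\qquad\mathcal B:=\sum_iW_i\Big(-3Q(Z_{a_i},\Pi a_i)+2\langle\sS Z_{a_i},\partial_{v_i}g\rangle+\tfrac94Q(Z_{a_i})\Big)\,.$$
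To estimate $\mathcal A$ we introduce the following constants:
\begin{gather*}
\alpha_0:=\tfrac15(2\sA_1+\sB_1-3\sB_0+\sN_1)-\tfrac{22}{15}\sS_0\,,\quad\alpha_1:=\tfrac{121}{225}\sS_0\,,\quad\nu:=5\sS_1+\tfrac{22}{15}\sS_0\,,\\
H_\ell:=2\sA_\ell+\sB_\ell-3\sB_0+\sN_1+\sS_1-2\sS_0\,,\qquad d_\ell:=\sN_\ell-\sN_1\,,\\
s_\ell:=\frac{(\ell+3)(2\ell-3)^2\sS_{\ell+1}+\ell(2\ell+9)^2\sS_{\ell-1}}{9(2\ell+3)}\quad(\ell\neq1)\,,\qquad s_1:=\tfrac4{45}\sS_2\,,\\
c_\ell:=H_\ell-0.957+\tfrac1{20}+\tfrac12d_\ell+\tfrac54d_\ell^2+0.605\,s_\ell\quad(\ell\geq2)\,.
\end{gather*}

\begin{lemma}\label{lemA}
We have
\begin{multline*}
\mathcal A\leq\omega(\sP_0-E)+0.2634+0.1181\,\mu_1+0.1073(\beta+\rho)^2+0.9448\,\beta\\
+\sum_iW_i(1.3879\,p_i-2.2927)b_i^2+\sum_{\ell\geq2}c_\ell\mu_\ell\,.
\end{multline*}
\end{lemma}

\begin{proof}
\emph{Step 1.} We first estimate each $Q(\phi_i)$. By Lemma \ref{jacobi},
$$Q(\phi_i)=Q_\sB(\Pi a_i)+\|\phi_i\|_\sS^2\,.$$
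Let $w:=g-g_1$ and $w^i:=a_i\cdot w$, so that $\|w\|^2=\beta+\rho$. For $v\in\R^5$, let $Y_v:=\frac23\partial_vg+(v\cdot x)g$. Then
$$\phi_i=a_i-w^ig-Y_{v_i}\,.$$
By \eqref{updown} we have $Y_v=\sum_\ell\big(\frac{3-2\ell}3g_\ell^++\frac{2\ell+9}3g_\ell^-\big)$, and the mean of $Y_v$ is $\frac{11}{15}Lv$. The mean of $w^ig$ is $\xi_i:=\int w^iw$. It satisfies $a_i\cdot\xi_i=\|w^i\|^2$ and $|\xi_i|^2\leq(\beta+\rho)\|w^i\|^2$.

If $p_i>0$, set $e_i:=v_i/\sqrt{p_i}$. If $p_i=0$, set $e_i:=0$. Young's inequality gives
$$\|\phi_i\|_\sS^2\leq\sS_0\big|(1-\tfrac{11}{15}p_i)a_i-\xi_i\big|^2+(1+5p_i)\|(w^ig)^\circ\|_\sS^2+(p_i+\tfrac15)\|Y_{e_i}^\circ\|_\sS^2\,,$$
and $\|(w^ig)^\circ\|_\sS^2\leq\sS_1\big(\|w^i\|^2-|\xi_i|^2\big)$ by Lemma \ref{mono}(i). We add \eqref{QPi} for $\sT=\sB$, in which we write $\sN g=\sN_1g+y$ with $y:=\sum_\ell d_\ell g_\ell$. Since $\sB_0+\sS_0=\sP_0$, the result is
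\begin{multline}\label{onedir}
Q(\phi_i)\leq\sP_0-E+p_i(\alpha_0+\alpha_1p_i)+\sum_{\ell\neq1}(H_\ell+\nu p_i)\|g^i_\ell\|^2\\
+(\sS_0-\sS_1)(\beta+\rho)\|w^i\|^2+(p_i+\tfrac15)\|Y^\circ_{e_i}\|_\sS^2+\int(g^i)^2\,g\cdot y-q_\sB(g^i)\,.
\end{multline}

\emph{Step 2.} We multiply \eqref{onedir} by $W_i$ and sum over $i$. The terms containing $\|w^i\|^2$ add up to at most $(\sS_0-\sS_1)(\beta+\rho)^2$. The nonzero $e_i$ are part of an orthonormal basis of $\R^5$, so \eqref{weights} and \eqref{sumv} give
$$\sum_iW_i(p_i+\tfrac15)\|Y_{e_i}^\circ\|_\sS^2\leq0.605\sum_\ell s_\ell\mu_\ell\,.$$
Next, since $|g|=1$,
\begin{align*}
\int(g\cdot Wg)(g\cdot y)&\leq\tfrac12\langle g,y\rangle+\big\|(W-\tfrac12)g\big\|\,\|y\|\\
&\leq\sum_\ell\big(\tfrac12d_\ell+\tfrac54d_\ell^2\big)\mu_\ell+\tfrac15\sum_{i,\ell}(W_i-\tfrac12)^2\|g^i_\ell\|^2\,.
\end{align*}
For $\ell\neq1$ we bound $\frac15(W_i-\frac12)^2$ by $\frac1{20}$. Finally we apply \eqref{qlow} with $\kappa=\frac34$. As $I_\ell(\sB)\geq0.638$ for $\ell\geq2$ (Lemma \ref{app2}) and $\sqrt{W_i}\geq W_i$, we get
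$$-\sum_iW_i\,q_\sB(g^i)\leq\tfrac9{16}I_1(\sB)-\tfrac3{10}I_1(\sB)\sum_i\sqrt{W_i}\,p_i-0.957\sum_{i,\,\ell\geq2}W_i\|g_\ell^i\|^2\,.$$

\emph{Step 3.} We collect the terms according to their degree, using the values in Lemma \ref{app2}. Note first that $\frac9{16}I_1(\sB)\leq0.2634$ and $\sS_0-\sS_1\leq0.1073$.

For $\ell\geq2$ we have $H_\ell-0.957\geq2\nu$, whence $W_i(H_\ell-0.957+\nu p_i)\leq H_\ell-0.957$. The terms of degree $\ell$ are therefore at most $c_\ell\mu_\ell$.

The terms of degree $0$ are at most
$$\sum_iW_i(H_0+\nu p_i)b_i^2+\big(\tfrac1{20}+\tfrac12d_0+\tfrac54d_0^2+0.605\,s_0\big)\beta\,,$$
and the last bracket is less than $0.9448$.

Since $p_i=2(1-W_i)$ when $W_i>0$, the terms of degree $1$ add up to $0.605\,s_1\mu_1+\sum_ip_iF(W_i)$, where
$$F(t):=t\big(\alpha_0+2\alpha_1(1-t)\big)-\tfrac3{10}I_1(\sB)\sqrt t+\tfrac1{25}(t-\tfrac12)^2\,.$$
We have $\sqrt t-\frac94t+\frac{27}{16}t^2=\frac1{16}\sqrt t\,(3\sqrt t-2)^2(3\sqrt t+4)\geq0$. Therefore
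$$F(t)\leq0.01+0.04562\,t-0.04298\,t^2\leq0.02211\qquad\text{for } t\geq0\,.$$
As $\sum_ip_i=5\mu_1$ and $0.605\,s_1\leq0.0075$, these terms are at most $0.1181\,\mu_1$.
\end{proof}

\begin{lemma}\label{lemB}
We have
\begin{multline*}
\mathcal B\leq-(2.8025-1.6245\,\beta)\Big(\omega\beta-\sum_iW_ib_i^2\Big)+0.7895\,\beta-0.3158\sum_iW_ip_ib_i^2\\
+\beta\big(\tfrac8{27}+\beta+\rho\big)+\tfrac94\|z\|^2+3.166\,\beta\rho+0.027\,\rho\,.
\end{multline*}
\end{lemma}

\begin{proof}
\emph{Step 1.} Consider the linear field of skew-symmetric matrices
$$M(x):=(WLx)\wedge b=\sum_iW_i(v_i\cdot x)\,a_i\wedge b\,,$$
and set $J_\ell:=\int g_{\ell+1}\cdot M g_\ell$. A direct computation gives $J_0=\frac15\sum_iW_ip_i\beta_i\geq0$. By \eqref{weights}, the operator norm of $M(x)$ is at most $(8\beta/27)^{1/2}$, so that $\sum_{\ell\geq2}|J_\ell|\leq(8\beta/27)^{1/2}\rho$. From \eqref{updown} and the skew-symmetry of $M$ we obtain
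$$\sum_iW_i\langle\sS Z_{a_i},\partial_{v_i}g\rangle=\sum_{\ell\geq0}\theta_\ell J_\ell\,,\qquad\theta_\ell:=(\ell+4)\sS_\ell+\ell\,\sS_{\ell+1}\,.$$
The term $J_1$ is too large to be estimated directly, but the equation allows us to remove it. Indeed \eqref{EL} gives the conservation law
$$0=\langle\sA g,Mg\rangle=\sum_{\ell\geq0}(\sA_{\ell+1}-\sA_\ell)J_\ell\,.$$
We may thus replace $\theta_\ell$ by
\begin{equation}\label{thetaprime}
\theta_\ell':=\theta_\ell-\frac{\theta_1}{\sA_2-\sA_1}(\sA_{\ell+1}-\sA_\ell)\,.
\end{equation}
We have $\theta_1'=0$. By Lemma \ref{app2}, $\theta_0'\leq-0.2935$ and $|\theta_\ell'|\leq0.3$ for $\ell\geq2$. Hence
\begin{equation}\label{cross}
\begin{aligned}
2\sum_iW_i\langle\sS Z_{a_i},\partial_{v_i}g\rangle&\leq-0.587J_0+0.327\sqrt\beta\,\rho\\
&\leq-0.587J_0+\beta\rho+0.027\,\rho\,.
\end{aligned}
\end{equation}

\emph{Step 2.} By \eqref{QZPi},
$$-\sum_iW_i\,Q(Z_{a_i},\Pi a_i)=-\sR_0\sum_iW_i\beta_i+\int g\cdot(Wg\wedge b)(rb-z)\,.$$
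The quadratic form $\xi\mapsto\xi\cdot(W\xi\wedge b)b=W\xi\cdot\big(\beta\xi-(b\cdot\xi)b\big)$ vanishes at $\xi=b$ and is at most $\beta|\xi|^2$. Expanding $g$ in spherical harmonics, we deduce that $\int g\cdot(Wg\wedge b)b\leq J_0+\beta\rho$. Moreover $\|Wg\|^2\leq\frac8{27}+\beta+\rho$ by \eqref{weights}, so
$$3\Big|\int g\cdot(Wg\wedge b)z\Big|\leq3\sqrt\beta\,\|Wg\|\,\|z\|\leq\beta\big(\tfrac8{27}+\beta+\rho\big)+\tfrac94\|z\|^2\,.$$
Together with \eqref{QZ} and \eqref{cross}, this gives
\begin{multline*}
\mathcal B\leq-\big(3\sR_0-\tfrac94\sR_1-\tfrac94r\beta\big)\sum_iW_i\beta_i+(3r-0.587)J_0\\
+\beta\big(\tfrac8{27}+\beta+\rho\big)+\tfrac94\|z\|^2+(3r+1)\beta\rho+0.027\,\rho\,.
\end{multline*}
Here $3\sR_0-\frac94\sR_1\geq2.8025$ and $r\leq0.722$. Also $\sum_iW_i\beta_i=\omega\beta-\sum_iW_ib_i^2$, and $5J_0\leq\frac52\beta-\sum_iW_ip_ib_i^2$ by \eqref{weights}. The lemma follows.
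\end{proof}

\subsection{Proofs of Theorem \ref{main3} and Theorem \ref{main1}}\label{secproofs}

\begin{proof}[Proof of Theorem \ref{main3}]
Suppose that $g$ is not constant. By Proposition \ref{trace}, $n=5$ and $\beta\leq0.32$. We insert Lemmas \ref{lemA} and \ref{lemB} in \eqref{AB}.

The coefficient of $b_i^2$ is $W_i(0.5098-1.6245\,\beta+1.0721\,p_i)$, that is
\begin{multline*}
W_i\big(2.654-1.6245\,\beta-2.1442\,W_i\big)\leq\frac{(2.654-1.6245\,\beta)^2}{8.5768}\leq0.8213-0.9\,\beta\,.
\end{multline*}
By Lemma \ref{app2}(iii), $\sum_{\ell\geq2}c_\ell\mu_\ell+\frac94\|z\|^2\leq\frac72\delta+1.172\,\rho$. By \eqref{energy} and the table in Lemma \ref{app2}, $\sP_0-E\leq-0.1268+1.6977\,\beta-\delta$. Therefore
\begin{multline*}
0\leq-\omega\big(0.1268+\delta+(1.1048-1.6245\,\beta)\beta\big)+0.2634+0.1181(1-\beta-\rho)\\
+\tfrac72\delta+1.199\,\rho+0.1073(\beta+\rho)^2+2.8519\,\beta+0.1\,\beta^2+4.166\,\beta\rho\,.
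\end{multline*}
The coefficient of $\omega$ is negative, so by \eqref{weights} we may replace $\omega$ by $\frac72+\frac52(\beta+\rho)$. The terms containing $\delta$ then reduce to $-\frac52(\beta+\rho)\delta$, and $\delta\geq(\sA_2-\sA_1)\rho\geq1.2475\,\rho$. We arrive at
\begin{multline*}
0\leq\big(-0.0623+0.764\,\rho-3.011\,\rho^2\big)\\
+\beta\big(-1.45+3.132\,\beta+4.062\,\beta^2\big)+\beta\rho\big(-1.5+4.062\,\beta\big)\,.
\end{multline*}
The first bracket is less than $-0.013$ for every $\rho$. The other two are negative for $0\leq\beta\leq0.32$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Theorem \ref{known}(ii), it suffices to prove that
\begin{equation}\label{lower}
\bar\ell(m)\geq\min\{m-1,5\}=n_\star-1\,.
\end{equation}
In view of Theorem \ref{known}(iv), we may argue by induction. Let $3\leq n\leq\min\{m-1,5\}$, assume that $\bar\ell(m)\geq n-1$, and let $u:\R^n\to\Sp^{m-1}$ be a $0$-homogeneous minimizing $1/2$-harmonic map. Its singular set is locally finite and invariant under dilations, so $u$ is smooth away from the origin. Let $\varphi$ be as in \eqref{stable}. The second derivative at $\varepsilon=0$ of the energy of $(u+\varepsilon\varphi)/\sqrt{1+\varepsilon^2|\varphi|^2}$ is the difference of the two sides of \eqref{stable}. Hence $u$ is stable, and it is constant by Theorem \ref{main3}. Thus $\bar\ell(m)\geq n$.
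\end{proof}

\section{Singular minimizers}

\subsection{The equator map}
The next proposition adapts the classical argument based on Hardy's inequality, see \cite{JK,SU}.

\begin{proposition}\label{equator}
For $m\geq6$, the map $u(x)=(x/|x|,0)$ is a minimizing $1/2$-harmonic map from $\R^6$ into $\Sp^{m-1}$.
\end{proposition}

\begin{proof}
By \eqref{eigen} with $n=6$, we have $(-\Delta)^{\frac12}u=\frac{15}8|x|^{-1}u$. This holds in the sense of distributions in $\R^6$, since both sides are homogeneous of degree $-1$. Let $v$ be a competitor in a ball $D$, and set $w:=v-u$. Then $u\cdot w=-\frac12|w|^2$, so that
$$2\mathcal E(v,D)-2\mathcal E(u,D)=\int_{\R^6}\big|(-\Delta)^{\frac14}w\big|^2\,\de x-\frac{15}8\int_{\R^6}\frac{|w|^2}{|x|}\,\de x\,.$$
By Herbst's inequality \cite{Herb}, the first integral is at least $\sP_0\int_{\R^6}|w|^2/|x|\,\de x$, where $\sP_0=2\Gamma(7/4)^2/\Gamma(5/4)^2$. By Lemma \ref{mono}(ii), $\sP_0>2>\frac{15}8$.
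\end{proof}

\subsection{Singularities forced by the degree}
Boundary data of nonzero degree should force a singularity, but one has to keep it away from the edge of the domain. We do this by working in a wide slab.

\begin{proposition}\label{degree}
For $m\geq3$, we have $\bar\ell(m)\leq m-1$.
\end{proposition}

\begin{proof}
By Theorem \ref{known}(ii), it is enough to find a bounded free boundary minimizer with $n=m$ which has a singular point. Let $R$ be a large even integer, $G:=D_{4R}\times(0,1)$, and $f(\mathbf x):=x/|x|$. Since $m\geq3$, we have $\mathbf E(f,G)\leq CR^{m-2}$. Here and below, $C$ depends only on $m$. Let $v$ minimize $\mathbf E(\cdot,G)$ among the maps with $|v|=1$ on $\partial^0G$ and $v=f$ on the rest of $\partial G$. Projecting on the closed unit ball, we may assume that $|v|\leq1$.

Fix $x_0\in\partial D_{2R}$. For $1\leq j\leq R/2$, set $G_j:=D_{2j}(x_0)\times(0,1)$ and $\mathbf E_j:=\mathbf E(v,G_j)$. In these sets $|\nabla f|\leq C/R$. For $j<R/2$, choose cut-off functions $\zeta(x)$ and $\eta(x)$, with values in $[0,1]$ and gradients bounded by $2$, such that
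\begin{itemize}
\item $\zeta=1$ in $D_{2j}(x_0)$ and $\zeta=0$ outside $D_{2j+1}(x_0)$;
\item $\eta=1$ in $D_{2j+1}(x_0)$ and $\eta=0$ outside $D_{2j+2}(x_0)$.
\end{itemize}
Let $w:=v+\zeta(f-v)$, so that $|w|\leq1$.

We restore the constraint by the projection method of \cite{HKL}. For $|a|<\frac12$, let $\pi_a$ be the projection of the unit ball on $\Sp^{m-1}$ along the rays issuing from $a$. It is the identity on $\Sp^{m-1}$, and it satisfies $|\nabla\pi_a(\xi)|\leq C/|\xi-a|$ and $|\pi_a(\xi)-\xi|\leq C(1-|\xi|)$. Since $m\geq3$, the function $|\xi-a|^{-2}$ is locally integrable in $a$. Averaging over $a$, we find one such that $\pi_a(w)\in H^1(G_{j+1};\Sp^{m-1})$, its trace is $\pi_a$ of the trace of $w$, and $\mathbf E(\pi_a(w),G_{j+1})\leq C\,\mathbf E(w,G_{j+1})$.

The map $\widetilde w:=w+\eta(\pi_a(w)-w)$ is a competitor for $v$, and it equals $v$ outside $G_{j+1}$. Where $\nabla\eta\neq0$, we have $w=v$ and $|\pi_a(w)-w|\leq C|v-f|$. Moreover $v=f$ on $\{x_{n+1}=1\}$ and $\partial_{n+1}f=0$, so Poincar\'e's inequality on vertical segments gives
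$$\int_{G_{j+1}\setminus G_j}|v-f|^2\,\de\mathbf x\leq C(\mathbf E_{j+1}-\mathbf E_j)\,.$$
By minimality,
$$\mathbf E_j\leq\mathbf E(\widetilde w,G_{j+1})\leq C(\mathbf E_{j+1}-\mathbf E_j)+Cj^mR^{-2}\,.$$
Hence $\mathbf E_j\leq\tau\,\mathbf E_{j+1}+j^mR^{-2}$ with $\tau:=C/(C+1)<1$. Iterating, we obtain
$$\mathbf E_1\leq C\tau^{R/2}R^{m-2}+CR^{-2}\,.$$
Thus $\mathbf E_1$ and $\int_{G_1}|v-f|^2\,\de\mathbf x$ tend to $0$ as $R\to\infty$, uniformly in $x_0$. For $R$ large, Theorem \ref{known}(iii) then shows that $v(\cdot,0)$ is continuous near $\partial D_{2R}$, and that $|v(x,0)-x/|x||<1$ on $\partial D_{2R}$. So $v(\cdot,0)$ has degree one on this sphere, and it cannot be continuous in $D_{2R}$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
Propositions \ref{equator} and \ref{degree}, Theorem \ref{known}(iv) and \eqref{lower} show that $\bar\ell(m)=n_\star-1$ for every $m\geq2$. Hence there is a non constant $0$-homogeneous minimizing $1/2$-harmonic map $u_0:\R^{n_\star}\to\Sp^{m-1}$. For $m\geq6$ we take the equator map. By Theorem \ref{main1} and homogeneity, $\sing(u_0)=\{0\}$.

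For $n>n_\star$, set $u(x',x''):=u_0(x')$ on $\R^{n_\star}\times\R^{n-n_\star}$. Then $u^\e(x',x'',x_{n+1})=u_0^\e(x',x_{n+1})$. Any competitor for $u^\e$ restricts, for almost every $x''$, to a competitor for $u_0^\e$ in a large half ball. Integrating in $x''$, we see that $u^\e$ is a free boundary minimizer. By Theorem \ref{known}(i), $u$ is minimizing in $\R^n$, and its singular set is $\{0\}\times\R^{n-n_\star}$.\qed

\appendix
\section{Numerical constants}

All the values below come from \eqref{eigen}. For $n=3$ and $n=5$ they are rational expressions in $\pi$. Table entries and values following $\approx$ are rounded to the digits shown.

\begin{lemma}\label{app1}
For $n=3,4,5$ we have $I_\ell(\sP)\geq I_1(\sP)$ for all $\ell\geq1$. With $U_n,V_n$ as in \eqref{UV}, we have the following values.
$$\begin{array}{c|cccccc}
n&\sR_0&\sR_1&\sA_1&I_1(\sP)&U_n&V_n\\\hline
3&0.63662&0.29756&1.27324&0.59511&-0.6366&-0.7611\\
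4&1.09422&0.55626&1.50000&0.46512&-0.1642&-1.5728\\
5&1.57080&0.84883&1.69765&0.38057&\phantom{-}0.9365&-2.0098
\end{array}$$
In particular $\sR_1<\sR_0<\sA_1$ and $3\sR_1>2r$.
\end{lemma}

\begin{proof}
For $n=3,4,5$ respectively, $\sP_0$ equals $\frac2\pi$, $2\Gamma(\frac54)^2/\Gamma(\frac34)^2$, $\frac\pi2$, and $\sA_1$ equals $\frac4\pi$, $\frac32$, $\frac{16}{3\pi}$. Moreover $\sP_1=(n-1)^2/(4\sP_0)$ and $\widetilde\sP_1=\frac{n+3}{n-1}\sP_0$. This gives the table, and shows that $\widetilde\sP_1-\sP_1$ exceeds $0.33$, $0.49$, $0.59$ respectively. For $\ell\geq2$, Lemma \ref{mono}(ii) yields $\widetilde\sP_\ell-\sP_\ell<\frac{n-2}{n+2}+\frac1{4n}$, which is less than $0.29$, $0.40$, $0.48$ respectively.
\end{proof}

\begin{lemma}\label{app2}
Let $n=5$.

{\rm(i)} The first eigenvalues are as follows.
$$\begin{array}{c|cccccc}
\ell&\sP_\ell&\sB_\ell&\sA_\ell&\sR_\ell&\sS_\ell&\sN_\ell\\\hline
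0&1.570796&1.273240&0&1.570796&0.297557&1.273240\\
1&2.546479&2.356194&1.697653&0.848826&0.190285&0.658542\\
2&3.534292&3.395305&2.945243&0.589049&0.138986&0.450062\\
3&4.527074&4.417865&4.074367&0.452707&0.109209&0.343498
\end{array}$$
Consequently
\begin{gather*}
\alpha_0\approx0.081648\,,\quad\alpha_1\approx0.160019\,,\quad\nu\approx1.38784\,,\quad H_0\approx-2.29277\,,\\
H_2\approx5.71979\,,\quad I_1(\sB)\approx0.468257\,,\quad I_2(\sB)\approx0.64944\,,\quad\theta_0'\approx-0.29354\,,\\
d_0\approx0.61470\,,\quad d_2\approx-0.20848\,,\quad s_0=\sS_1\,,\quad s_1\approx0.01235\,,\quad s_2\approx1.02956\,.
\end{gather*}

{\rm(ii)} For $\ell\geq2$, we have $H_\ell\geq H_2$ and $I_\ell(\sB)\geq0.638$.

{\rm(iii)} For $\ell\geq2$, we have $c_\ell+\frac94(\sR_1-\sR_\ell)^2\leq\frac72(\sA_\ell-\sA_1)+1.172$.

{\rm(iv)} For $\ell\geq2$, the numbers defined in \eqref{thetaprime} satisfy $|\theta_\ell'|\leq0.3$.
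\end{lemma}

\begin{proof}
From \eqref{eigen} we get
$$\sP_0=\frac\pi2\,,\qquad\sP_\ell\sP_{\ell+1}=(\ell+2)^2\,,\qquad\sB_\ell=\frac{(\ell+1)(\ell+2)}{\sP_\ell}\,,\qquad\sR_\ell=\frac2{\sB_\ell}\,,$$
which gives (i). With $t=\ell+\frac32$ we have $\sB_\ell=(t^2-\frac14)/\sP_\ell$, so Lemma \ref{mono}(ii) implies
\begin{equation}\label{SB}
\sS_\ell<\frac1{2\ell+3}\,,\qquad\ell+\frac32-\frac1{2\ell+3}<\sB_\ell<\ell+\frac32\,.
\end{equation}

(ii) The sequence $H_\ell$ is increasing by Lemma \ref{mono}. For $\ell\geq3$, \eqref{SB} gives $\widetilde\sB_\ell-\sB_\ell<\frac4{2\ell+3}\leq\frac49$. Hence $I_\ell(\sB)>\sB_1-\sB_0-\frac49>0.638$.

(iii) For $\ell=2$, the left hand side is less than $5.538$, and $\frac72(\sA_2-\sA_1)>4.366$. Let $\ell\geq3$ and $\delta_\ell:=\sA_\ell-\sA_1\geq2.376$. Since $\sB_\ell=\sA_\ell+\sN_\ell$ and $\sN_\ell\leq\sN_3$, we have $H_\ell\leq3\sA_\ell-3.2225$ and $\frac12d_\ell\leq-0.1575$. By Lemma \ref{mono}(i) and the inequality $4\sB_1(\sB_\ell-\sB_1)\leq\sB_\ell^2$,
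$$d_\ell^2\leq(\sR_1-\sR_\ell)^2=\frac{4(\sB_\ell-\sB_1)^2}{\sB_1^2\,\sB_\ell^2}\leq\frac{\sB_\ell-\sB_1}{\sB_1^3}\leq0.0765\,\delta_\ell\,.$$
By \eqref{SB},
$$9s_\ell\leq\frac{(\ell+3)(2\ell-3)^2}{(2\ell+3)(2\ell+5)}+\frac{\ell(2\ell+9)^2}{(2\ell+3)(2\ell+1)}\leq(\ell-2)+(\ell+8)\,.$$
Since $\sA_\ell>\ell+\frac32-\sR_3>\ell+1$, it follows that $0.605\,s_\ell\leq0.1345(\sA_\ell+2)$. Altogether, the left hand side of (iii) is at most $3.403\,\delta_\ell+1.304\leq\frac72\delta_\ell+1.08$.

(iv) Write $\sP_\ell=\ell+\frac32+\varepsilon_\ell$. For $\ell\geq2$, Lemma \ref{mono}(ii) gives $0<\varepsilon_\ell<\frac1{28}$ and $0<\varepsilon_{\ell+1}<\frac1{36}$. Since $\sB_\ell=\frac{\ell+1}{\ell+2}\sP_{\ell+1}$ and $\sB_{\ell+1}=\frac{\ell+3}{\ell+2}\sP_\ell$, we find
$$\theta_\ell=1+\frac{(3\ell+8)\varepsilon_\ell-(3\ell+4)\varepsilon_{\ell+1}}{\ell+2}\in(0.91,\,1.125)\,.$$
Also $0\leq\sR_\ell-\sR_{\ell+1}=\frac{2(\sB_{\ell+1}-\sB_\ell)}{(\ell+1)(\ell+3)}\leq\frac{16}{105}$ by \eqref{SB}. Therefore
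$$\sA_{\ell+1}-\sA_\ell=1+\varepsilon_{\ell+1}-\varepsilon_\ell+\sR_\ell-\sR_{\ell+1}\in(0.96,\,1.19)\,.$$
As $\theta_1/(\sA_2-\sA_1)\approx0.8740$, we conclude that $|\theta_\ell'|\leq0.3$.
\end{proof}

\end{document}
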